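\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[round]{natbib}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{assumption}{Assumption}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{algorithm}{Algorithm}

\newcommand{\F}{\mathbb{F}_2}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\MAJ}{\mathrm{MAJ}}
\newcommand{\LSPN}{\mathrm{LSPN}}
\newcommand{\Ber}{\mathrm{Ber}}
\newcommand{\poly}{\mathrm{poly}}

\title{\bf MAJround: Noiseless juntas are as hard to learn as sparse parities with low noise}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
A $K$-junta is a Boolean function of $N$ variables that depends on at most $K$ of them. Feldman, Gopalan, Khot and Ponnuswami showed that learning juntas from uniform examples reduces to learning sparse parities with noise. We prove a converse for low noise rates. If $(\log N)$-juntas can be weakly learned in polynomial time from \emph{noiseless, uniform} examples, then parities of $\Omega(\log(1/\eta))$ out of $n$ variables can be recovered in polynomial time at every noise rate $1/n\le\eta\le1/\log n$. If $k$-sparse parities with noise $n^{-\epsilon}$ require time $n^{\Omega(k)}$, then $K$-juntas require time $N^{\Omega(\sqrt K)}$ for every $K$ from a large constant up to $\log N$. For learners with polynomially many examples the bound is $N^{\Omega(K)}$, which is optimal. These bounds pass to decision trees and DNF formulas. The reduction, called MAJround, converts a batch of noisy parity samples into one noiseless example of a majority of parities, with an error that is exponentially small in the batch size. It also gives a depth-two weak pseudorandom function. A one-sided variant shows, from parities with constant noise, that learning from positive and unlabeled examples is computationally harder than PAC learning.
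\end{abstract}

\section{Introduction}

A response often depends on only a few of the many variables that were recorded. The basic Boolean model of this situation is the \emph{junta problem} \citep{BL97}. We see uniformly random points of $\{0,1\}^N$, labeled without error by an unknown function of $K$ coordinates, and we must predict new labels. Exhaustive search takes about $N^K$ steps. The algorithms of \citet{MOS04} and \citet{Val15} improve only the constant in the exponent. \citet{FGKP09} showed that a fast algorithm for sparse parities with noise would remove this barrier. This paper concerns the opposite implication: does a fast algorithm for noiseless juntas have to solve a noisy parity problem?

\subsection{Motivating application: Decision trees}

A $(\log N)$-junta is a decision tree with at most $N$ leaves and a DNF formula with at most $N$ terms. Lower bounds for juntas therefore apply to both classes. Polynomial-size decision trees can be learned in time $N^{O(\log N)}$ \citep{EH89}, and no polynomial-time algorithm is known even for uniform examples.

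\citet{KST24} connected decision tree learning to the decoding of linear codes. Their lower bounds use a worst-case distribution and require the learner to output a tree. They asked whether hardness under the uniform distribution can be based on learning parities with noise. Our results do this for the sparse, low-noise form of that problem, and they allow the learner to output any circuit.

\subsection{Problem setup}

Fix a secret $s\in\F^n$ and a noise rate $\eta$. A \emph{noisy parity sample} is a pair
\begin{equation}\label{eq:lpn}
(a,\ \langle a,s\rangle+e),\qquad a\text{ uniform on }\F^n,\quad e\sim\Ber(\eta)\text{ independent of }a.
\end{equation}
A \emph{null sample} is a uniform element of $\F^n\times\F$. In the problem $\LSPN(n,k,\eta)$ we receive independent samples \eqref{eq:lpn} and must output $s$ with probability at least $2/3$, for every $s$ with at most $k$ nonzero entries. The case $k=n$ is learning parity with noise (LPN).

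\begin{definition}
An \emph{$(m,T,\gamma)$-learner} for $K$-juntas on $N$ variables receives $m$ independent examples $(x,f(x))$, with $x$ uniform on $\F^N$, and runs in time $T$. For every $K$-junta $f$, with probability at least $2/3$, it outputs a circuit $g$ with $\PP_x(g(x)=f(x))\ge1/2+\gamma$.
\end{definition}

Our hard functions are majorities of parities. For odd $\ell$, let $\MAJ(v)=1$ if $v\in\F^\ell$ has more than $\ell/2$ ones, and let $\MAJ(v)=0$ otherwise. Define
\begin{equation}\label{eq:f}
f_s(X,y):=\MAJ(Xs+y),\qquad X\in\F^{\ell\times n},\quad y\in\F^\ell .
\end{equation}
This function has $\ell(n+1)$ variables. If $s$ is $k$-sparse, at most $\ell(k+1)$ of them are relevant.

The difficulty is that the learner promises nothing once a label is wrong or the inputs cease to be uniform. It may also ask for many more than $1/\eta$ examples, and many more than $2^K$. The noise must therefore be removed almost perfectly, even on the inputs where the majority is decided by a single vote.

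\subsection{Our contributions}

\begin{itemize}
\item We give an algorithm, MAJround, that turns $\ell$ noisy parity samples into one uniform, correctly labeled example of $f_s$. It does not know $s$, and its error in total variation is $\eta^{\Omega(\ell)}$ whenever $\eta\ell$ is below a small constant.
\item We reduce sparse parities with noise rate $1/\log n$ to weak learning of noiseless juntas under the uniform distribution. To our knowledge this is the first converse to the reduction of \citet{FGKP09}. It does not cover constant noise rates.
\item We derive a conditional trade-off. A learner for $K$-juntas with $N^\sigma$ examples and time $N^\tau$ must have $\sigma\tau=\Omega(K)$. This applies to constant $K$, so it excludes fixed-parameter algorithms.
\item We show that \eqref{eq:f} is a weak pseudorandom function under low-noise LPN. We also separate learning from positive and unlabeled examples from PAC learning under constant-noise LPN.
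\end{itemize}

Section~\ref{sec:alg} describes MAJround, and Section~\ref{sec:hard} states the consequences for juntas. Sections~\ref{sec:prf} and~\ref{sec:pu} treat the two further applications. Full proofs are in the supplement.

\medskip\noindent{\bf Notation:} We write $|v|$ for Hamming weight and $\one$ for the all-ones vector. Logarithms are to base $2$. A batch of $\ell$ samples is written $(A,b)$, with $A\in\F^{\ell\times n}$ and $b\in\F^\ell$. Measures on finite sets are row vectors, and inequalities between them are entrywise. The rate $\eta$ is a known rational number with $O(\log n)$ bits, and all size parameters are efficiently computable. Running times of our reductions are in expectation. We put $c_0:=2^{-19}$ and make no attempt to optimize constants.

\section{MAJround algorithm}\label{sec:alg}

We first recall how to correlate the errors within a batch. We then choose the correlation so that the error vector is nearly uniform on one half of the cube. Throughout this section,
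\begin{equation}\label{eq:par}
\ell\ge2^{17}\text{ is odd},\qquad 0<\eta\le2^{-12}/\ell ,
\end{equation}
and we set
\[
h:=(\ell-1)/2,\qquad r:=\lfloor\ell/2^{17}\rfloor,\qquad t:=\lceil\ell/4\rceil,\qquad H:=\{z\in\F^\ell:|z|\le h\}.
\]
Thus $H=\MAJ^{-1}(0)$ and $H+\one=\MAJ^{-1}(1)$. Let $u$ be the uniform distribution on $H$.

\subsection{Prior approach: Affine mixing of samples}

Adding samples together adds their errors, and the new coefficient matrix does not reveal which samples were added. \citet{GMR24} use this fact, building on \citet{ACPS09}, to produce batches with weakly dependent noise. We need it in the following form.

\begin{lemma}\label{lem:mix}
Let $\omega$ be randomness that is independent of the batch $(A,b)$ and determines an invertible $M\in\F^{\ell\times\ell}$ and a vector $c\in\F^\ell$. Put $(X,y):=(MA,\ Mb+c)$.
\begin{itemize}
\item[(i)] Suppose $b=As+e$, where $A$ is uniform and $e$ is independent of $A$. Then $X$ is uniform and independent of $(\omega,e)$, and $Xs+y=Me+c$.
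\item[(ii)] Suppose $(A,b)$ is uniform. Then $(X,y)$ is uniform and independent of $\omega$.
\end{itemize}
\end{lemma}

To simulate examples of $f_s$ with label $0$, it is enough to make $Me+c$ uniform on $H$. The obvious choice is $M=I$ and $c\sim u$. Then $c+e$ leaves $H$ with probability of order $\eta\sqrt\ell$, which is far too large. Keeping $c$ away from the boundary of $H$ repairs the labels but destroys uniformity. The theorem of \citet{GMR24} does not apply either. Its target distributions are close to uniform on the whole cube, whereas ours vanishes on half of it.

\subsection{MAJround: Directing the errors inward}

We let $M$ depend on $c$. Near the boundary of $H$, we choose $M$ so that every error of low weight erases at least as many ones of $c$ as it creates. The matrix comes from the unique-neighbor argument for expander codes \citep{SS96}.

\begin{lemma}\label{lem:matrix}
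There are matrices $B,D\in\F^{\ell\times\ell}$ with the following properties.
\begin{itemize}
\item[(i)] Only the first $t$ rows of $B$ can be nonzero, and each column of $B$ has weight at most $5$.
\item[(ii)] $|Be|\ge|e|$ whenever $|e|\le r$.
\item[(iii)] $D$ is diagonal and $M_0:=B+D$ is invertible.
\end{itemize}
\end{lemma}

Call $z\in H$ a \emph{rim point} if $|z|>h-r$, and a \emph{core point} otherwise. A rim point has at least $t$ ones. To each $z\in H$ we attach a random invertible matrix
\begin{equation}\label{eq:Mz}
M_z:=\begin{cases} I&\text{if $z$ is a core point},\\ \Pi M_0&\text{if $z$ is a rim point},\end{cases}
\end{equation}
where $\Pi$ is uniform among the coordinate permutations that send $\{1,\dots,t\}$ into the support of $z$.

Let $\bar e$ have the law $\Ber(\eta)^{\ell}$ conditioned on weight at most $r$, independently of $\Pi$. Let $P(z,\cdot)$ be the law of $z+M_z\bar e$. This kernel moves mass away from the boundary, so it need not preserve $u$. The next lemma says that the drift can be cancelled exactly by starting from a different distribution.

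\begin{lemma}\label{lem:nu}
The kernel $P$ is a stochastic matrix on $H$. There is a permutation-invariant probability distribution $\nu$ on $H$ such that $\nu P=u$.
\end{lemma}

The main point of Lemma~\ref{lem:nu} is that $\nu$ is nonnegative. As in \citet{GMR24}, we obtain the mixing distribution by solving a linear system perturbatively.

\begin{algorithm}[MAJround]\label{alg:main}
The input is a batch $(A,b)$ of $\ell$ samples.
\begin{enumerate}
\item Draw $z\sim\nu$, and then draw $M_z$ as in \eqref{eq:Mz}.
\item Draw an independent uniform bit $\beta$.
\item Output the point $(X,y):=(M_zA,\ M_zb+z+\beta\one)$ with the label $\beta$.
\end{enumerate}
\end{algorithm}

\begin{proposition}\label{prop:sim}
Assume \eqref{eq:par}.
\begin{itemize}
\item[(i)] For every $s\in\F^n$, on samples from \eqref{eq:lpn}, the output of Algorithm~\ref{alg:main} is within total variation distance $\eta^{c_0\ell}$ of $((X,y),f_s(X,y))$ with $(X,y)$ uniform.
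\item[(ii)] On null samples, the output is a uniform point with an independent uniform label.
\end{itemize}
\end{proposition}

The three lemmas and Proposition~\ref{prop:sim} are proved in Section~\ref{s:alg}.

\subsection{Running time}\label{sec:time}

The matrix $M_0$ and the distribution $\nu$ are computed once, in time $2^{O(\ell)}\poly(n)$. The random construction in the proof of Lemma~\ref{lem:matrix} succeeds with probability above $1/2$, and it can be checked by enumeration.

By symmetry, $\nu$ is determined by its masses on the $h+1$ weight layers. For a rim point $z$ we have $|z+\Pi M_0\bar e|=|\Pi^{-1}z+M_0\bar e|$. Here $\Pi^{-1}z$ is uniform among the vectors of weight $|z|$ whose first $t$ entries are ones. Hence each transition probability between layers is a sum over at most $4^\ell$ pairs of vectors, and the same holds for core points. The transition matrix between layers is stochastic with diagonal entries above $1/2$, so it is invertible. Solving one linear system gives the layer masses as rational numbers with $\poly(\ell,\log n)$ bits. After that, each call of Algorithm~\ref{alg:main} takes time $\poly(n,\ell)$.

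\section{Hardness guarantee}\label{sec:hard}

We now apply MAJround to the junta problem. Several kinds of evidence for the hardness of this problem are known. \citet{BFKL93} proposed a particular junta, the sum of a parity and a majority, and took its hardness as an assumption. \citet{ABW10} derived hardness of learning juntas from combinatorial assumptions about sparse graphs. \citet{DV21} derived distribution-free hardness of learning DNF formulas from local pseudorandom generators. Most recently, \citet{Var26} used subexponential hardness of learning with errors to prove superpolynomial lower bounds for juntas whose size exceeds a sublogarithmic threshold, and hence for decision trees.

Our result differs from these in its starting point, which is the very problem that juntas were known to reduce to. It holds for the uniform distribution, and it gives a growing exponent already for constant $K$.

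\subsection{Assumptions}

The reductions below are unconditional. To turn them into lower bounds we use either of two assumptions.

\begin{assumption}\label{a1}
For every $c>0$, the problem $\LSPN(n,\lfloor c\log\log n\rfloor,1/\lceil\log n\rceil)$ has no polynomial-time algorithm.
\end{assumption}

Assumption~\ref{a1} holds if, at this noise rate, the best exponent of $n$ for fixed sparsity $k$ is unbounded in $k$.

\begin{assumption}\label{a2}
There are constants $\epsilon\in(0,1)$, $\kappa>0$ and $k_0$ such that, for every function $k=k(n)$ with $k_0\le k\le\log n$, no algorithm solves $\LSPN(n,k,1/\lceil n^\epsilon\rceil)$ in time $n^{\kappa k}$ for all large $n$.
\end{assumption}

Both assumptions agree with the known algorithms. For low noise, \citet{GRV11} need time about $n^{k/2}$, and \citet{CSZ25} need time $O(\eta n/k)^k$.

\subsection{Guarantee}

We first give the reduction with free parameters.

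\begin{proposition}\label{prop:red}
Assume \eqref{eq:par}, and let $N\ge\ell(n+1)$ and $K\ge\ell(k+1)$. Suppose that $K$-juntas on $N$ variables have an $(m,T,\gamma)$-learner with
\begin{equation}\label{eq:budget}
\big(m+\lceil12/\gamma^2\rceil\big)\,\eta^{c_0\ell}\le1/10 .
\end{equation}
Then $\LSPN(n,k,\eta)$ can be solved in time $\poly(N,m,T,1/\gamma,2^\ell)$.
\end{proposition}

Two choices of $\ell$ give our main theorem.

\begin{theorem}\label{thm:main}
\begin{itemize}
\item[(a)] Suppose that $\lfloor\log N\rfloor$-juntas have a learner with $m,T,1/\gamma\le N^a$ for a constant $a\ge1$. Then there is $c>0$, depending only on $a$, such that $\LSPN(n,k,\eta)$ can be solved in time $\poly(n)$ whenever
\[
1/n\le\eta\le1/\log n\qquad\text{and}\qquad k\le c\log(1/\eta).
\]
\item[(b)] For every $\epsilon\in(0,1)$ there is an integer $C\ge2$ such that the following holds for large $n$. Let $k,\sigma,\tau$ be positive integers with $\sigma\le\min\{\tau,\log n\}$. Suppose that $(C\sigma k)$-juntas on $N=n^2$ variables have a learner with $m,\gamma^{-2}\le N^\sigma$ and $T\le N^\tau$. Then $\LSPN(n,k,1/\lceil n^\epsilon\rceil)$ can be solved in time $n^{C\tau}$.
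\end{itemize}
\end{theorem}

\begin{corollary}\label{cor:lower}
\begin{itemize}
\item[(a)] Under Assumption~\ref{a1}, none of the following can be learned with inverse-polynomial advantage in polynomial time from noiseless uniform examples: $\lfloor\log N\rfloor$-juntas, decision trees with $N$ leaves, and DNF formulas with $N$ terms.
\item[(b)] Under Assumption~\ref{a2}, there is $c>0$ with the following property. Let $K=K(N)\le\log N$, and let the integers $1\le\sigma\le\tau$, which may depend on $N$, satisfy $\sigma\tau\le cK$. Then $K$-juntas have no learner with $m,\gamma^{-2}\le N^\sigma$ and $T\le N^\tau$.
\end{itemize}
\end{corollary}

The proofs are in Section~\ref{s:hard}. We add four comments.

\begin{itemize}
\item \citet{FGKP09} reduce $K$-juntas to $K$-sparse parities with noise rate up to $1/2-2^{-K}$. The junta problem thus lies between the low-noise and high-noise versions of the same parity problem. We do not show that these two versions are equivalent.
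\item Taking $\sigma=\tau$ in Corollary~\ref{cor:lower}(b) gives the time bound $N^{\Omega(\sqrt K)}$ for constant advantage. In particular there is no algorithm with running time $F(K)\,N^{O(1)}$, for any function $F$. For decision trees and DNF formulas of size $N$ the bound is $N^{\Omega(\sqrt{\log N})}$.
\item Taking $\sigma$ constant gives $N^{\Omega(K)}$ for learners with polynomially many examples. Exhaustive search matches this up to the constant in the exponent. With unrestricted examples, the square root cannot be removed using the functions \eqref{eq:f}. They can be learned in time $N^{O(k)}$ by enumerating $s$, and in time $N^{O(\ell)}$ by Gaussian elimination, since their degree over $\F$ is at most $\ell$.
\item With $\beta=0$, MAJround outputs batches of parity samples whose noise vector is nearly uniform on $H$. The linearization method of \citet{AG11} solves this structured-noise problem from $n^{O(\ell)}$ batches. Our proof shows that, for $\ell=O(\log n)$, solving it from $n^{c_0\epsilon\ell}/10$ batches is as hard as LPN with noise $1/\lceil n^{\epsilon}\rceil$.
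\end{itemize}

\section{Weak pseudorandom functions}\label{sec:prf}

A keyed family $(f_s)$ is a \emph{weak pseudorandom function} if, for a random key, polynomially many pairs $(x,f_s(x))$ with uniform $x$ are computationally indistinguishable from uniform pairs. For learning with errors, \citet{BPR12} obtained such families by rounding. A single bit cannot be rounded, so LPN needs another method. \citet{ABGKR14} and \citet{BCGIKS21} proposed constant-depth candidates with parity gates. \citet{DJK25,DJK26} constructed weak, and then strong, pseudorandom functions of logarithmic depth from LPN with noise $n^{-\epsilon}$. Proposition~\ref{prop:sim} shows that one majority gate can play the role of rounding.

\begin{corollary}\label{cor:prf}
Let $\eta=1/\lceil\log n\rceil$. Suppose that, for uniform $s\in\F^n$, polynomially many samples \eqref{eq:lpn} are computationally indistinguishable from null samples. Let $\ell$ be the largest odd integer not exceeding $2^{-12}/\eta$. Then \eqref{eq:f} is a weak pseudorandom function.
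\end{corollary}

For each key this function is a majority of $O(\log n)$ parities. The hypothesis follows from its analogue at noise $n^{-\epsilon}$, because noise can always be added. The security is only superpolynomial, since Gaussian elimination breaks the family in time $n^{O(\log n)}$.

\section{Positive and unlabeled examples}\label{sec:pu}

In the model of \citet{Den98}, the learner receives unlabeled examples from a distribution and positive examples from the same distribution conditioned on the label $1$. With probability at least $2/3$ it must reach error $\varepsilon$, in time polynomial in the size of the problem and in $1/\varepsilon$. \citet{DGL05} showed how to simulate statistical query algorithms in this model. They left open whether it contains every PAC learnable class, and suggested complements of lattices as a counterexample.

Consider the complements of linear subspaces of $\F^N$, that is, the disjunctions of parities. On $\{0,1\}^N$ these are the complements of the lattices between $2\mathbb{Z}^N$ and $\mathbb{Z}^N$. They are PAC learnable in polynomial time by taking the span of the negative examples \citep{HSW92}. In the positive and unlabeled model only one label has to be simulated, and this allows constant noise.

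\begin{theorem}\label{thm:pu}
Suppose that disjunctions of parities can be learned in polynomial time from positive and unlabeled examples, even only under the uniform distribution and with the probability of the positive class given. Then LPN can be solved in polynomial time for some constant noise rate $\eta>0$.
\end{theorem}

Hence, if LPN is hard at every constant noise rate, complements of lattices separate the two models. Corollary~\ref{cor:prf} and Theorem~\ref{thm:pu} are proved in Section~\ref{s:app}.

\section{Conclusion}

A hidden change of basis can make independent errors nearly uniform on half of the cube. It follows that a fast learner for noiseless juntas, decision trees or DNF formulas under the uniform distribution would solve sparse parity problems with low noise. Two questions remain open. The first is whether the junta reduction extends to constant noise, since our correction of the drift needs $\eta\ell$ to be small. The second is whether another family of juntas gives the exponent $\Omega(K)$ with no limit on the number of examples.

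\newpage
\setcounter{section}{0}
\setcounter{equation}{0}
\renewcommand{\thesection}{S\arabic{section}}
\renewcommand{\theequation}{S\arabic{equation}}
\begin{center}{\Large\bf SUPPLEMENTARY MATERIAL}\end{center}

\section{Proofs for Section~\ref{sec:alg}}\label{s:alg}

\subsection{Proof of Lemma~\ref{lem:mix}}

For (i), condition on $(\omega,e)$. The matrix $A$ remains uniform, and $A\mapsto MA$ is a bijection. So $X$ is uniform under every such conditioning. Also $y=MAs+Me+c=Xs+Me+c$. For (ii), condition on $\omega$ and note that $(A,b)\mapsto(MA,Mb+c)$ is a bijection. \qed

\subsection{Proof of Lemma~\ref{lem:matrix}}

Let each column of $B$ be the sum of five unit vectors. Draw all these unit vectors independently and uniformly from the first $t$. Then (i) holds.

Fix $e$ of weight $j$ with $1\le j\le r$. The vector $Be$ is a sum of $5j$ independent draws. Call a draw a \emph{repeat} if it equals an earlier one, and let $R$ be the number of repeats. Exactly $5j-R$ positions are hit, and at most $R$ of them are hit more than once. Hence $|Be|\ge5j-2R$, and $|Be|<j$ forces $R>2j$.

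Given the earlier draws, each draw is a repeat with probability at most $5j/t\le20j/\ell$. Therefore
\[
\PP(|Be|<j)\le\binom{5j}{2j}\Big(\frac{20j}{\ell}\Big)^{2j}\le\Big(\frac{12800\,j^2}{\ell^2}\Big)^{j}.
\]
There are at most $(3\ell/j)^j$ vectors of weight $j$, and $j/\ell\le2^{-17}$. So (ii) fails with probability at most
\[
\sum_{j=1}^{r}\Big(\frac{38400\,j}{\ell}\Big)^j\le\sum_{j\ge1}0.3^{\,j}<\frac12 .
\]

Fix $B$ satisfying (i) and (ii). We choose $D_{11},\dots,D_{\ell\ell}$ in order so that every leading principal minor of $B+D$ equals $1$. The empty minor is $1$. The $i$th minor is $D_{ii}$ times the $(i-1)$st minor, plus a term that does not depend on $D_{ii}$. One of the two values of $D_{ii}$ therefore makes it $1$. The case $i=\ell$ gives (iii). \qed

\subsection{Proof of Lemma~\ref{lem:nu}}

\subsubsection{Outline}

We first check that $P$ keeps all its mass in $H$. We then write $P$ as a multiple of the identity plus a nonnegative matrix with small column sums. Finally we invert $P$ by a series whose first term dominates the rest at every point.

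\subsubsection{The kernel stays in $H$}

Let $|e|\le r$. If $z$ is a core point, then $|z+e|\le(h-r)+r=h$.

If $z$ is a rim point, then $\Pi Be$ is supported inside the support of $z$, so $|z+\Pi Be|=|z|-|Be|$. By Lemma~\ref{lem:matrix} we have $|e|\le|Be|\le5|e|$ and $|\Pi De|\le|e|$. It follows that
\begin{equation}\label{eq:inward}
|z|-6|e|\ \le\ |z+M_ze|\ \le\ |z|-|Be|+|e|\ \le\ |z| .
\end{equation}
In both cases $z+M_ze\in H$, so $P$ is stochastic on $H$.

\subsubsection{Bounding the column sums}

Since $M_z$ is invertible, $z+M_z\bar e=z$ if and only if $\bar e=0$. Hence
\[
P=qI+L,\qquad q:=\PP(\bar e=0)\ge(1-\eta)^\ell\ge1-2^{-12},
\]
where $L(z,w):=\PP(\bar e\ne0,\ z+M_z\bar e=w)$. For $1\le j\le r$,
\begin{equation}\label{eq:pj}
\PP(|\bar e|=j)\le\frac{\PP(|\bar e|=j)}{\PP(\bar e=0)}=\binom{\ell}{j}\Big(\frac{\eta}{1-\eta}\Big)^j\le(2\eta\ell)^j\le2^{-11j}.
\end{equation}
We claim that
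\begin{equation}\label{eq:col}
\sum_{z\in H}L(z,w)\le\frac14\qquad\text{for every }w\in H .
\end{equation}

The core points contribute at most $\sum_{z\ne w}\PP(\bar e=z+w)\le1-q\le2^{-12}$.

Let $S(w)$ be the contribution of the rim points, and let $\rho$ be any coordinate permutation. The map $\Pi\mapsto\rho\Pi$ is a bijection from the permutations allowed for $z$ in \eqref{eq:Mz} to those allowed for $\rho z$. Thus $L(\rho z,\rho w)=L(z,w)$ for rim points, and this identity is clear for core points. In particular $S(w)$ depends only on $i:=|w|$. Summing over all $w$ of weight $i$ and using \eqref{eq:inward} gives
\begin{equation}\label{eq:layer}
\binom{\ell}{i}S(w)\le\sum_{j=1}^{r}\PP(|\bar e|=j)\cdot\#\{\text{rim points }z:\ i\le|z|\le i+6j\}.
\end{equation}
If $i\le h-7r$, the right side is zero. Otherwise $i\ge\ell/3$. For every $i'\ge\ell/3$ we have
\[
\binom{\ell}{i'+1}\le2\binom{\ell}{i'},
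\]
because $\ell-i'\le2(i'+1)$. So the count in \eqref{eq:layer} is at most $\binom{\ell}{i}\sum_{d=0}^{6j}2^d\le2\cdot64^j\binom{\ell}{i}$. By \eqref{eq:pj},
\[
S(w)\le2\sum_{j\ge1}32^{-j}=\frac{2}{31}.
\]
Since $2/31+2^{-12}<1/4$, this proves \eqref{eq:col}.

\subsubsection{Inverting the kernel}

Because $u$ is constant on $H$, \eqref{eq:col} says that $uL\le u/4$. As $L$ is nonnegative and $q\ge3/4$, induction gives
\[
0\le u(L/q)^j\le3^{-j}u\qquad\text{for all }j\ge0 .
\]
Therefore the series
\[
\nu:=\frac1q\sum_{j\ge0}(-1)^j\,u(L/q)^j
\]
converges, and
\[
\nu\ge\frac1q\Big(1-\sum_{j\ge1}3^{-j}\Big)u=\frac{u}{2q}>0 .
\]
The sum in $\nu P=q\nu\,(I+L/q)$ telescopes to $u$. Since $P$ is stochastic, $\nu$ has the same total mass as $u$, namely $1$. Every term of the series is permutation invariant, so $\nu$ is as well. \qed

\subsection{Proof of Proposition~\ref{prop:sim}}

We apply Lemma~\ref{lem:mix} with $\omega=(z,M_z,\beta)$ and $c=z+\beta\one$. Part (ii) of the proposition follows at once from part (ii) of the lemma.

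For (i), let $e\sim\Ber(\eta)^\ell$ be the error vector of the batch. Its total variation distance from $\bar e$ is
\[
\PP(|e|>r)\le\binom{\ell}{r+1}\eta^{r+1}\le\Big(\frac{3\ell\eta}{r+1}\Big)^{r+1}\le(2^{19}\eta)^{r+1},
\]
where we used $r+1>\ell/2^{17}$. Condition \eqref{eq:par} gives $\eta\le2^{-29}$, so $2^{19}\eta\le\eta^{1/3}$. The distance is therefore at most $\eta^{(r+1)/3}\le\eta^{c_0\ell}$.

It remains to show that the output has exactly the required law when the error vector is $\bar e$. By Lemma~\ref{lem:nu}, the vector $w:=z+M_z\bar e$ is uniform on $H$. It is independent of $\beta$. The sets $H$ and $H+\one$ partition $\F^\ell$ into halves, so $v:=w+\beta\one$ is uniform on $\F^\ell$ and $\beta=\MAJ(v)$. By Lemma~\ref{lem:mix}(i), $X$ is uniform and independent of $v$, and $y=Xs+v$. Hence $(X,y)$ is uniform and $\beta=\MAJ(Xs+y)=f_s(X,y)$. \qed

\section{Proofs for Section~\ref{sec:hard}}\label{s:hard}

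\subsection{From testing to recovery}

We use a standard search-to-decision argument (see e.g.\ \citealp{Reg09}).

\begin{lemma}\label{lem:search}
Suppose a test accepts samples \eqref{eq:lpn} with secret $s$ with probability at least $1/2$, and accepts null samples with probability at most $1/10$. Then $s$ can be recovered with probability at least $2/3$ from $O(n\log n)$ runs of the test.
\end{lemma}

\begin{proof}
Fix $i$, and replace the coordinate $a_i$ of every sample by a fresh uniform bit. If $s_i=0$, the law of the samples is unchanged. If $s_i=1$, the label contains the discarded uniform bit as a summand, so the samples become null. Run the test on $O(\log n)$ independent sets of modified samples, and declare $s_i=0$ if at least a quarter of the runs accept. By Hoeffding's inequality the error probability is at most $1/(3n)$. A union bound over $i$ finishes the proof.
\end{proof}

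\subsection{Proof of Proposition~\ref{prop:red}}

Let $m':=\lceil12/\gamma^2\rceil$, and consider the following test.
\begin{enumerate}
\item Apply Algorithm~\ref{alg:main} to $m+m'$ independent batches. Pad each point with uniform bits to length $N$.
\item Run the learner for at most $T$ steps on the first $m$ examples. Let $g$ be its circuit, or the constant $0$ if it outputs none.
\item Accept if $g$ is correct on at least a fraction $1/2+\gamma/2$ of the other $m'$ examples.
\end{enumerate}
By Hoeffding's inequality, given $g$, the fraction in step 3 deviates from its mean by $\gamma/2$ or more in a specified direction with probability at most $\exp(-m'\gamma^2/2)\le\exp(-6)$.

Suppose the samples come from \eqref{eq:lpn} with $|s|\le k$. Then $f_s$ is a $K$-junta. By Proposition~\ref{prop:sim}(i) and \eqref{eq:budget}, the $m+m'$ examples are jointly within total variation distance $1/10$ of independent uniform examples of $f_s$. So the test accepts with probability at least $2/3-\exp(-6)-1/10>1/2$.

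Suppose the samples are null. By Proposition~\ref{prop:sim}(ii), the last $m'$ labels are uniform and independent of $g$ and of the points. So the test accepts with probability at most $\exp(-6)<1/10$.

Lemma~\ref{lem:search} now recovers $s$, and Section~\ref{sec:time} gives the running time. \qed

\subsection{Proof of Theorem~\ref{thm:main}}

In both parts we take $N=n^2$, and we may assume that $n$ is large and $k\ge1$.

\emph{Part (a).} Put $\Lambda:=\log(1/\eta)$, so that $\log\log n\le\Lambda\le\log n$. Let $C':=(4a+1)/c_0$, and let $\ell$ be the least odd integer that is at least $C'\log n/\Lambda$. Then
\[
2^{17}\le\ell\le\frac{2C'\log n}{\Lambda},\qquad \eta\ell\le\frac{2C'}{\log\log n}\le2^{-12},\qquad \ell(n+1)\le N .
\]
In particular \eqref{eq:par} holds. Take $c:=1/(4C')$. For $k\le c\Lambda$ we have
\[
\ell(k+1)\le2k\ell\le\log n\le\lfloor\log N\rfloor .
\]
Moreover $m+\lceil12/\gamma^2\rceil\le14n^{4a}$, while $\eta^{c_0\ell}=2^{-c_0\Lambda\ell}\le n^{-4a-1}$. So \eqref{eq:budget} holds. Since $2^\ell\le n$ for large $n$, Proposition~\ref{prop:red} gives a polynomial running time.

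\emph{Part (b).} Let $\eta=1/\lceil n^\epsilon\rceil$, and let $\ell$ be the least odd integer that is at least $3\sigma/(c_0\epsilon)$. Then
\[
2^{17}\le\ell\le\frac{4\sigma}{c_0\epsilon}=O_\epsilon(\log n).
\]
Hence \eqref{eq:par} holds and $\ell(n+1)\le N$. If $C\ge8/(c_0\epsilon)$, then $\ell(k+1)\le C\sigma k$. Moreover $m+\lceil12/\gamma^2\rceil\le14n^{2\sigma}$, while $\eta^{c_0\ell}\le n^{-3\sigma}$. So \eqref{eq:budget} holds.

Each of $N,m,T,1/\gamma,2^\ell$ is at most $n^{O_\epsilon(\tau)}$. By Proposition~\ref{prop:red}, the running time is at most $n^{C\tau}$ once $C$ is large enough in terms of $\epsilon$. \qed

\subsection{Proof of Corollary~\ref{cor:lower}}

\emph{Part (a).} A learner for any of the three classes learns $\lfloor\log N\rfloor$-juntas. Theorem~\ref{thm:main}(a) with $\eta=1/\lceil\log n\rceil$ then contradicts Assumption~\ref{a1}.

\emph{Part (b).} Take $\epsilon,\kappa,k_0$ from Assumption~\ref{a2} and $C$ from Theorem~\ref{thm:main}(b). Choose $c>0$ so that
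\[
\frac1{2cC}\ge\max\{1,\ k_0,\ C/\kappa\}.
\]
Suppose a learner as in the statement exists. At $N=n^2$, put $k:=\lfloor K/(C\sigma)\rfloor$. Since $K/(C\sigma)\ge\tau/(cC)\ge2$, we have
\[
k\ge\frac{\tau}{2cC}\ge\max\{k_0,\ C\tau/\kappa\}.
\]
Also $K\le2\log n$ gives $k\le\log n$ and $\sigma\le cK\le\log n$. The learner handles $(C\sigma k)$-juntas, because $C\sigma k\le K$. Theorem~\ref{thm:main}(b) therefore solves $\LSPN(n,k,1/\lceil n^\epsilon\rceil)$ in time $n^{C\tau}\le n^{\kappa k}$. This contradicts Assumption~\ref{a2}. \qed

\section{Proofs for Sections~\ref{sec:prf} and~\ref{sec:pu}}\label{s:app}

\subsection{Proof of Corollary~\ref{cor:prf}}

For large $n$, condition \eqref{eq:par} holds and $\ell=\Theta(\log n)$. So Algorithm~\ref{alg:main} and its preprocessing take expected polynomial time. The only unbounded loops are repeated trials with constant success probability. Stopping each after $n$ trials gives a strict time bound and adds a negligible error.

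By Proposition~\ref{prop:sim}, the algorithm maps null samples to uniform pairs. It maps samples \eqref{eq:lpn} to uniform examples of $f_s$, with error $\eta^{c_0\ell}=n^{-\Omega(\log\log n)}$ per example. Over polynomially many examples the total error is negligible. A distinguisher for $(f_s)$ with non-negligible advantage would therefore contradict the hypothesis. \qed

\subsection{Proof of Theorem~\ref{thm:pu}}

Let $\ell:=\lceil\log n\rceil$. Condition \eqref{eq:par} is not needed here. Define $\phi_s(X,y):=1$ if $Xs+y\ne0$, and $\phi_s(X,y):=0$ otherwise. This is a disjunction of $\ell$ parities. Under the uniform distribution its positive class has the known probability $1-2^{-\ell}$.

At accuracy $\varepsilon:=2^{-\ell}/8$, the learner uses at most $n^a$ steps and examples, for an integer constant $a\ge1$. Fix $\eta:=2^{-a-3}$.

\emph{Simulating the examples.} Unlabeled examples are uniform, so we generate them directly. For a positive example, take a batch $(A,b)$ and a uniformly random invertible matrix $M$, and output
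\[
(X,y):=(MA,\ M(b+\one)).
\]
By Lemma~\ref{lem:mix}, $X$ is uniform and independent of $Xs+y=M(e+\one)$. Given any $e\ne\one$, the vector $M(e+\one)$ is uniform on $\F^\ell\setminus\{0\}$. So the output is within total variation distance $\PP(e=\one)=\eta^\ell\le n^{-a-3}$ of a true positive example.

Run the learner for at most $n^a$ steps, and let $g$ be its hypothesis, or the constant $1$ if it outputs none. With probability at least $2/3-n^{-3}$, the error of $g$ is at most $\varepsilon$.

\emph{Testing the hypothesis.} Let $Q$ be the law of $(MA,Mb)$ for a fresh batch and a fresh uniformly random invertible $M$. Let $U$ be the uniform law, and put
\[
\Delta(g):=Q(g=0)-U(g=0).
\]
Suppose the samples come from \eqref{eq:lpn}. With probability $(1-\eta)^\ell\ge(7/8)^\ell$ the batch has no errors, and then $(MA,Mb)$ is a uniform negative example of $\phi_s$. If $g$ has error at most $\varepsilon$, it equals $0$ on at least a fraction $7/8$ of the negative examples, and $U(g=0)\le2^{-\ell}+\varepsilon\le2/n$. Since $\log(8/7)<1/5$, for large $n$ we obtain
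\[
\Delta(g)\ge(7/8)^{\ell+1}-2/n\ge n^{-1/4}.
\]
If instead the samples are null, then $Q=U$ by Lemma~\ref{lem:mix}(ii), so $\Delta(g)=0$ for every $g$.

Estimate $\Delta(g)$ from $n$ draws of $Q$ and $n$ draws of $U$, and accept if the estimate exceeds $n^{-1/4}/2$. By Hoeffding's inequality, the estimation error is below $n^{-1/4}/2$ with probability $1-o(1)$. The test thus accepts samples \eqref{eq:lpn} with probability at least $2/3-o(1)$, for every $s$, and accepts null samples with probability $o(1)$. Lemma~\ref{lem:search} recovers $s$ in polynomial time. \qed

\end{document}
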